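\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{rema}[theo]{Remark}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sJ}{\mathsf{J}}

\begin{document}
\title{The sharp Besov range for non-uniqueness of smooth solutions\\ to the hyperdissipative Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
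\maketitle
\hrule

\begin{abstract}
We study the Navier--Stokes equations with dissipation $(-\Delta)^\beta$, $\beta>1$, on $\T^d$, $d\ge2$. Chen, Liu and Yin proved that solutions which are smooth for positive times are non-unique for some arbitrarily small data in $B^{s}_{\infty,1}$ if $s<-\beta$. We find the exact threshold in every scale $B^s_{p,q}$, $1\le p,q\le\infty$. It is
\[
s_*=\max\Big\{-\beta,\ \ -\beta+\frac dp-\frac d2,\ \ 1-2\beta+\frac dp\Big\}.
\]
More precisely, apart from one borderline family at $\beta=1+\frac d2$, uniqueness holds if and only if $B^s_{p,q}$ embeds in $H^{-\beta}\cap B^{1-2\beta}_{\infty,\infty}$, and otherwise it fails for arbitrarily small data. The main step is the construction, for every $1<\beta<1+\frac d2$, of a continuum of global smooth solutions with a common datum in the critical space $B^{1+d-2\beta}_{1,\infty}$. This range extends to twice the Lions exponent.
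\end{abstract}
\noindent{\sl Keywords:} Non-uniqueness, hyperdissipative Navier--Stokes equations, Besov spaces, Kolmogorov flow

\vskip 0.2cm
\noindent{\sl AMS Subject Classification:} 35Q30, 35A02, 76D03

\tableofcontents

\section{Introduction}
This paper concerns the incompressible Navier--Stokes system with hyperdissipation,
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+\dv(u\otimes u)+(-\Delta)^\beta u+\nabla P=0,\\
\dv u=0,
\end{cases}
\end{equation}
for a velocity $u$ and a pressure $P$ on $\T^d=(\mathbb R/2\pi\mathbb Z)^d$, with $d\ge2$ and $\beta>1$. Its scaling symmetry is $u\mapsto\lambda^{2\beta-1}u(\lambda^{2\beta}t,\lambda x)$. The critical Besov spaces are therefore $B^{1-2\beta+d/p}_{p,q}$, and the energy is critical at the Lions exponent $\beta=\frac{d+2}4$.

At and above this exponent, Leray--Hopf solutions are unique \cite{Lions}. Below it, convex integration gives non-unique weak solutions of finite energy in dimension three; see Buckmaster--Vicol \cite{BV} for $\beta=1$ and Luo--Titi \cite{LT}. Fujii \cite{Fujii} (for $\beta=1$) and Cheskidov--Hou \cite{CH} obtained non-unique mild solutions in Besov spaces from singular stationary flows. These constructions do not give solutions that are smooth at all positive times.

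For $\beta=1$, small data in critical spaces up to $BMO^{-1}$ generate global smooth solutions \cite{Kato,KT}, whereas norm inflation occurs in $B^{-1}_{\infty,q}$ for $q>2$ \cite{BP,Yoneda}. For $\beta>1$, Cheskidov--Dai \cite{CD} found norm inflation at the subcritical regularity $-\beta$.

Coiculescu--Palasek \cite{CP} constructed two smooth solutions with the same large $BMO^{-1}$ datum for $\beta=1$, following Palasek's work on a dyadic model \cite{Palasek}. Miao--Nie--Ye \cite{MNY} treated the planar case, and Cheskidov--Dai--Palasek \cite{CDP} obtained non-uniqueness from smooth data by an inverse cascade. Our starting point is the following result of Chen--Liu--Yin \cite[Theorem 1.1]{CLY}: if $\beta>1$ and $s<-\beta$, there are arbitrarily small data in $B^s_{\infty,1}$ with two solutions that are smooth for $t>0$ and continuous in $B^s_{\infty,1}$. The index $-\beta$ is optimal for $p=\infty$. For $p<\infty$ their theorem again gives only $s<-\beta$, which may be far below the range of the well-posedness theory. For $\beta=1$, the same authors showed in \cite{CLY2} that $q=2$ is the threshold in the scale $B^{-1}_{\infty,q}$.

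Another route, proposed by Jia--\v Sver\'ak \cite{JS}, is through instability. With an external force it was carried out by Albritton--Bru\'e--Colombo \cite{ABC}, and by Khor--Miao--Su \cite{KMS} up to the Lions exponent. For the unforced equation with $\beta=1$ and $d=3$ there are computer-assisted proofs by Hou--Wang--Yang \cite{HWY} and Cadiot--Ionescu--Jia--Palasek \cite{CIJP}; the latter reaches $H^s$ for all $s<\frac12$. Analytic proofs were given by Hou--Qin--Song--Zhang \cite{HQSZ}, using a cascade of swirls, and, as reported in \cite{CIJP}, by Buckmaster--Coiculescu--Li, using a discretely self-similar flow.

\subsection{Main result}
As in \cite{CLY}, we work with solutions in the class
\begin{equation}\label{class}
C^\infty((0,1]\times\T^d)\cap C([0,1];B^s_{p,q}(\T^d)).
\end{equation}
Put $\bar s\triangleq-\beta+\max\{0,\frac dp-\frac d2\}$ and consider the two conditions
\begin{gather}
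s\ge1-2\beta+\tfrac dp,\label{C1}\\
s>\bar s,\qquad\text{or}\qquad s=\bar s\ \text{ and }\ q\le2.\label{C2}
\end{gather}
They say that $B^s_{p,q}$ embeds in $B^{1-2\beta}_{\infty,\infty}$ and in $H^{-\beta}$, respectively. Both theorems below concern all $d\ge2$, $\beta>1$, $1\le p,q\le\infty$ and $s\in\mathbb R$, with the exception of
\begin{equation}\label{exc}
\beta=1+\tfrac d2,\qquad p\le2,\qquad s=\bar s.
\end{equation}

\begin{theo}[Non-uniqueness]\label{T1}
Suppose that \eqref{C1} or \eqref{C2} fails. For every $\varepsilon>0$ there is a divergence-free $u_0$ with $\|u_0\|_{B^s_{p,q}}<\varepsilon$ for which \eqref{NS} has two distinct solutions in the class \eqref{class} with datum $u_0$.
\end{theo}

The next theorem shows that this range cannot be enlarged.

\begin{theo}[Uniqueness]\label{T2}
Suppose that \eqref{C1} and \eqref{C2} hold. Then two solutions of \eqref{NS} in the class \eqref{class} with the same datum, of any size, coincide.
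\end{theo}

\begin{rema}
The number $s_*$ in the abstract is thus the threshold for all $d,\beta,p,q$. It exceeds the index $-\beta$ of \cite{CLY} exactly when $p<\max\{2,\frac d{\beta-1}\}$. In the Sobolev scale it equals $\max\{-\beta,1+\frac d2-2\beta\}$. For example, if $d=3$ and $\beta=\frac32$, the range of non-uniqueness grows from $s<-\frac32$ to $s<-\frac12$ in $H^s$, and to $s<1$ in $B^s_{1,1}$.
\end{rema}

\begin{rema}
In the case \eqref{exc} both embeddings are borderline, and our uniqueness proof would need the false $L^1$ endpoint of the Hardy--Littlewood--Sobolev inequality. We do not settle this case.
\end{rema}

Theorem \ref{T1} follows by embeddings from two propositions. The first is the main part of the paper.

\begin{prop}\label{P1}
Let $1<\beta<1+\frac d2$, $s<s_1\triangleq1+d-2\beta$ and $\varepsilon>0$. There is a divergence-free $u_0\in B^{s_1}_{1,\infty}$ with $\|u_0\|_{B^s_{1,1}}<\varepsilon$ which is the datum of a continuum of distinct solutions
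\[
u\in C^\infty((0,\infty)\times\T^d)\cap L^\infty(0,\infty;B^{s_1}_{1,\infty})\cap\bigcap_{s'<s_1}C([0,\infty);B^{s'}_{1,1}).
\]
\end{prop}

The Lions exponent plays no role in the proof. Below it these solutions are continuous in $L^2$, and so they satisfy the energy equality.

\begin{prop}\label{P2}
Let $q>2$ and $E\triangleq B^{\kappa-\beta}_{p_0,q}$, where either
\[
\beta>1,\ p_0=\infty,\ \kappa=0,\qquad\text{or}\qquad\beta\ge1+\tfrac d2,\ p_0=1,\ 0<\kappa\le\tfrac d2,\ \kappa<\beta-1.
\]
There is a non-zero solution $u\in C^\infty((0,1]\times\T^d)\cap C([0,1];E)$ with $u(0)=0$. If $p_0=\infty$, it belongs to $L^\rho(0,1;L^\infty)$ for all $\rho<2$.
\end{prop}

\subsection{Main idea of the construction}
\subsubsection{Critical data}
In \cite{CP,CLY} a wave changes the previous one by order one through its time-integrated Reynolds stress. For the space-filling waves of \cite{CLY} this requires amplitude at least $N^\beta$ at frequency $N$, which explains the index $-\beta$. To reach the scaling line we use a single localized wave packet at each scale $L^{-k}$. Its stress is very small when seen from the next larger scale, so it must be amplified. Cascades of this general kind appear in \cite{Palasek,HQSZ}. Our amplifier is a slowly modulated Kolmogorov flow
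\[
Me^{-t}a(x)\cos x_d\,e_1,\qquad M\gg1,
\]
whose instability goes back to Meshalkin--Sinai \cite{MS}. There are three points to settle.

\textbf{(i)} The packets must not excite each other. We add a small correction to the data that cancels their own stresses to high order. It is found by solving the low frequencies backward in time.

\textbf{(ii)} A perturbation coming from smaller scales looks like a point stress $-\PP\dv(S\delta_0)$. If $S$ is diagonal and $S_{dd}>S_{11}$, the packet amplifies it by $e^{(\Lambda+o(1))M}$, where $\Lambda$ is the largest inviscid growth rate.

\textbf{(iii)} The amplified perturbation leaves behind a new point stress $S'$. The energy identity, together with information on the most unstable wave vectors, gives $S'_{dd}>S'_{11}$ again.

The size of $S'$ is roughly quadratic in that of $S$. A shooting argument near the repelling fixed point of this relation gives a continuum of solutions.

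\subsubsection{Zero data}
For Proposition \ref{P2} we repeatedly replace the datum of a smooth solution by high-frequency waves that regenerate it almost instantly, as in \cite{CDP}. The stress is shared among many frequencies to exploit $q>2$, as in \cite{BP,Yoneda,CLY2}. For $p_0=1$ the stress is first approximated by point masses, so that the waves can be concentrated.

\section{Preliminaries}
\subsection{Besov space}
Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ on $\{|\xi|\le1\}$ and supported in $\{|\xi|<2\}$. Let $\Delta_{-1}f$ be the mean of $f$, and let $\Delta_j=\chi(2^{-j}D)-\chi(2^{1-j}D)$ for $j\ge0$. We set
\[
\|f\|_{B^s_{p,q}}\triangleq\big\|(2^{js}\|\Delta_jf\|_{L^p})_{j\ge-1}\big\|_{\ell^q}.
\]
Bernstein's inequalities, the usual embeddings and Bony's decomposition \cite{BCD} are used freely.

\subsection{Notation and parameters}
Let $\PP$ be the Leray projection. We write $A=(-\Delta)^\beta$, $f\odot h=\frac12(f\otimes h+h\otimes f)$, $\la\xi\ra=1+|\xi|$, and
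\[
r=r_t\triangleq t^{\frac1{2\beta}},\qquad\cB(f,h)(t)\triangleq-\int_0^te^{-(t-\tau)A}\PP\dv(f\odot h)(\tau)\,d\tau .
\]
We split $\xi=(\xi_h,\xi_d)\in\mathbb R^{d-1}\times\mathbb R$. Since $|\PP(\xi)e_d|=|\xi_h|/|\xi|$, every matrix $F$ satisfies
\begin{equation}\label{struct}
|\PP(\xi)F\xi|\le|\xi_h||F|+|\xi||Fe_d|,\qquad|(\PP(\xi)F\xi)_d|\le|\xi_h||F|.
\end{equation}
On $\T^d_R=(\mathbb R/2\pi R\mathbb Z)^d$ we put $\hat f(\xi)=\int fe^{-ix\cdot\xi}dx$, and we give each point of $R^{-1}\mathbb Z^d$ the mass $(2\pi R)^{-d}$. Then $\widehat{fh}=\hat f*\hat h$ and $\|f\|_{L^2}=\|\hat f\|_{L^2}$.

In Sections \ref{S3} and \ref{S4} and Appendix \ref{AppA} we assume $1<\beta<1+\frac d2$ and set
\[
\gamma\triangleq d+2-2\beta>0,\qquad m\triangleq d+3.
\]
The constants $0<\Lambda_1<\Lambda$ are those of Proposition \ref{kolm}. We choose a small $\epsilon_0>0$, then a large integer $n_0\ge4m$, and then a large $M$. Let $G\triangleq e^{\Lambda M}$. Let $K$ and $L$ be the least powers of two with $K\ge e^{\epsilon_0M}$ and $L^\gamma\ge G^{1/2}$. We take $\epsilon_0$ so small that, for large $M$,
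\begin{equation}\label{par}
K^{100}\le\min\{L,\ L^\gamma,\ e^{(\Lambda-\Lambda_1)M}\}.
\end{equation}
Finally, let
\[
J\triangleq\lfloor K^{\frac1{5m}}\rfloor,\quad T\triangleq M^{6\beta},\quad t_0\triangleq TL^{-2\beta},\quad t_1\triangleq M^{-4},\quad\mu(t)\triangleq Me^{-t},\quad\Gamma(t)\triangleq\int_0^t\mu .
\]
The notation $X\lesssim Y$ means $X\le CY$, and $X\lessapprox Y$ means $X\le M^CY$, with $C$ independent of $M$. A constant $C_M$ may depend on $M$. No constant depends on $R$ or on the indices $k,k_0$ below. Any fixed positive power of $J$ dominates any fixed power of $M$.

In the \emph{$k$-th frame}, $k\ge0$, a vector field $f$ on $\T^d$ is replaced by
\[
L^{k(1-2\beta)}f(L^{-2\beta k}t,L^{-k}x),\qquad x\in\T^d_R,\quad R=L^k.
\]
For tensors the prefactor is squared. This preserves \eqref{NS}, and we keep the same letter for $f$ in all frames. Time $T$ in frame $k$ is time $t_0$ in frame $k-1$. Passing from frame $k$ to frame $k-1$ replaces the Fourier transform $\hat f(\xi)$ of a vector field by $L^{1-\gamma}\hat f(\xi/L)$.

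A vector field is \emph{admissible} if it is real, divergence-free, of mean zero, in $H^{3m}$, and equivariant under the reflections $x_j\mapsto-x_j$ for $2\le j\le d$.

\subsection{Organization of the paper}
Section \ref{S3} constructs the datum and an approximate solution for Proposition \ref{P1}. Section \ref{S4} follows a perturbation of it through one scale. Section \ref{S5} contains the iteration step for Proposition \ref{P2}. The main results are proved in Section \ref{S6}. The appendices treat the linearized Kolmogorov flow and collect standard estimates.

\section{Construction of the principal part of solutions with critical data}\label{S3}
On $\T^d_R$, with $R=L^k$ and $k\ge1$, let $a$ be the Fej\'er kernel given by $\hat a(\xi)=(2\pi K)^d\prod_i(1-K|\xi_i|)_+$. Since $K$ divides $R$,
\begin{equation}\label{fejer}
0\le a\le a(0)=\|\hat a\|_{L^1}=1,\qquad\|\hat a(\cdot+\eta)-\hat a\|_{L^1}\lesssim K|\eta|,\qquad\|\nabla^na\|_{L^p}\lesssim K^{\frac dp-n}.
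\end{equation}

\begin{defi}
Let $V\triangleq\mu(t)\cos x_d\,e_1$ and $U\triangleq aV$. Let $g_k$ be the field which equals $e^{-tA}\PP U(0)$ in frame $k$. For an integer $k_0\ge1$ we put $g\triangleq\sum_{k\ge k_0}g_k$.
\end{defi}

\begin{prop}\label{principal}
There are an admissible $\bar u\in C((0,\infty);H^{3m})$ and a symmetric tensor $\cR$, with the same reflection symmetries, such that
\begin{equation}\label{approx}
\partial_t\bar u+A\bar u+\PP\dv(\bar u\otimes\bar u-\cR)=0
\end{equation}
and the following hold.
\begin{enumerate}
\item[(a)] $|\hat{\bar u}(t,\xi)|\le C_M|\xi|^{1-\gamma}\la r\xi\ra^{-2m}$. For each $\xi\in\mathbb Z^d$ the limit $\hat u_0(\xi)\triangleq\lim_{t\to0}\hat{\bar u}(t,\xi)$ exists, and it tends to $0$ as $k_0\to\infty$.
\item[(b)] In every frame, $|\hat\cR|\le G^{-3}r^{\gamma-2\beta}\la r\xi\ra^{-2m}$. Moreover $|\hat{\bar u}|\le G^{-3}r^{\gamma-1}\la r\xi\ra^{-2m}$ where $r|\xi_h|\ge K^{-1/2}$.
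\item[(c)] In frame $k\ge k_0$, the field $b\triangleq\bar u-U$ satisfies
\[
\|\la r\xi\ra^{2m}\hat b(t)\|_{L^1}\le K^{-1/5}r^{1-2\beta},\qquad t_0\le t\le T.
\]
In frame $k_0$, the field $\bar u$ itself satisfies this bound for $t\ge T$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\vartheta\in(0,1)$ with $\gamma-1+\vartheta>0$. On $\T^d$ define
\begin{gather*}
\omega(t,\xi)\triangleq(1+rL^{k_0}+r|\xi|+Kr|\xi_h|)^{n_0},\\
\|f\|\triangleq\sup_{t>0}\Big(r^{2\beta-1}\|\omega\hat f\|_{L^1}+K^{-d}r^\vartheta\big\||\xi|^{\gamma-1+\vartheta}\omega\hat f\big\|_{L^\infty}\Big),\qquad\|f\|_*\triangleq\|f\|+K^{1/4}\|f_d\|.
\end{gather*}
The weight $\omega$ is submultiplicative in $\xi$. In a convolution evaluated at $\xi$, one of the two frequencies has length at least $|\xi|/2$. Hence
\begin{equation}\label{prod}
\|r^{2\beta-1}fh\|\lesssim\|f\|\|h\|.
\end{equation}
In frame $k$, the transform $\hat g_k$ is supported within $\sqrt d/K$ of $\pm e_d$, so
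\begin{equation}\label{gU}
|\hat g_k-\hat U|\lesssim K^{-1}e^{-t/2}|\hat U(0)|.
\end{equation}
On $\T^d$ we have $\omega\lesssim\la rL^k\ra^{n_0}$ on the support of $\hat g_k$. Summing the lacunary series and using $U_d=0$, we get $\|g\|\lesssim M$ and $\|g_d\|\lesssim M/K$. Thus $\|g\|_*\lesssim M$.

\textbf{A right inverse of $\partial_t+A$.} Define
\begin{equation}\label{green}
\widehat{\mathcal Gh}(t,\xi)\triangleq\int_0^\infty\big(\mathbf 1_{\tau<t}-\chi(r_\tau\xi)\big)e^{-(t-\tau)|\xi|^{2\beta}}\hat h(\tau,\xi)\,d\tau,\qquad\xi\ne0.
\end{equation}
Then $(\partial_t+A)\mathcal Gh=h$ for $h$ of mean zero. We claim that
\begin{equation}\label{greenb}
|\hat h|\le t^{-1}\la r\xi\ra|\hat f|\quad\Longrightarrow\quad\|\mathcal Gh\|\lesssim\|f\|.
\end{equation}
For $\nu\in\{2\beta-1,\vartheta\}$ consider the kernel
\[
\Big(\frac{r_t}{r_\tau}\Big)^\nu\frac{\omega(t,\xi)}{\omega(\tau,\xi)}\big|\mathbf 1_{\tau<t}-\chi(r_\tau\xi)\big|e^{-(t-\tau)|\xi|^{2\beta}}\frac{\la r_\tau\xi\ra}{\tau}.
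\]
If $\tau>t$, then $r_\tau|\xi|\le2$ on its support and the ratio of weights is at most $1$. The kernel is then $\lesssim\tau^{-1}(r_t/r_\tau)^\nu$. If $\tau<t$, then $r_\tau|\xi|\ge1$ and the ratio of weights is at most $(r_t/r_\tau)^{n_0}$. The kernel is then $\lesssim t^{-1}(1-\tau/t)^{-\frac1{2\beta}}$; for $\tau<t/2$ use $r_t/r_\tau\le r_t|\xi|$. These bounds do not depend on $\xi$ and have integral $O(1)$ in $\tau$, which proves \eqref{greenb}.

\textbf{The fixed point.} Let $\chi_t\triangleq\chi(K^{1/2}r_tD_h)$ and $\mathcal N(f,h)\triangleq-\mathcal G\chi_t\PP\dv(f\odot h)$. On the support of $\chi_t$ we have $|\xi_h|\le2K^{-1/2}r^{-1}$. So \eqref{struct}, \eqref{prod} and \eqref{greenb} give
\[
\|\mathcal N(f,h)_d\|\lesssim K^{-1/2}\|f\|\|h\|,\qquad\|\mathcal N(f,h)\|\lesssim K^{-1/2}\|f\|\|h\|+\|f_d\|\|h\|+\|f\|\|h_d\|.
\]
Therefore $\|\mathcal N(f,h)\|_*\lesssim K^{-1/4}\|f\|_*\|h\|_*$. We apply the contraction principle among admissible fields with Fourier coefficients continuous in $t>0$. It gives a solution of $v=\mathcal N(g+v,g+v)$ with $\|v\|_*\lesssim M^2K^{-1/4}$. Then \eqref{approx} holds with
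\[
\bar u\triangleq g+v,\qquad\cR\triangleq(1-\chi_t)(\bar u\otimes\bar u).
\]

\textbf{Proof of (a).} The assertions are clear for $g$. For $v$ and $r|\xi|\ge1$, the bound follows from $\|v\|\le1$. If $r|\xi|\le1$, only times with $r_\tau|\xi|\le2$ occur in \eqref{green}. By \eqref{prod}, the integrand is then at most
\[
C_M|\xi|^{1-\gamma}(r_\tau|\xi|)^{1-\vartheta}\tau^{-1}(1+r_\tau L^{k_0})^{-1}.
\]
Integration gives the bound, and dominated convergence gives both limits.

\textbf{Proof of (b).} The bounds are scale invariant, so we work on $\T^d$. The set $\{r|\xi_h|\ge K^{-1/2}\}$ contains the support of $\hat\cR$. On it,
\[
\omega\ge K^{(n_0-2m)/2}\la r\xi\ra^{2m},\qquad r^{-\vartheta}|\xi|^{1-\gamma-\vartheta}\le K^{\gamma/2}r^{\gamma-1}.
\]
Since $\|\bar u\|+\|r^{2\beta-1}\cR\|\lesssim M^2$ and $G\le K^{\Lambda/\epsilon_0}$, it suffices to take $n_0$ large in terms of $\epsilon_0$.

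\textbf{Proof of (c).} Write $b=v+(g_k-U)+\sum_{j\ne k}g_j$, and consider the scale invariant quantity $r^{2\beta-1}\|\la r\xi\ra^{2m}\hat b\|_{L^1}$. The first two terms contribute $O(M^2K^{-1/4})$, by \eqref{gU}. The terms with $j<k$ contribute $O(M(M^3/L)^{2\beta-1})$. For $j>k$ the time in frame $j$ is at least $TL^{2\beta(j-k-1)}$, so these terms contribute $O(Me^{-T/4})$. In frame $k_0$ and for $t\ge T$, this last estimate applies to the whole of $g$.
\end{proof}

\section{Construction of the perturbation}\label{S4}
In this section we work in a fixed frame $k\ge k_0$. By \eqref{approx}, $u=\bar u+w$ solves \eqref{NS} if and only if
\begin{equation}\label{weq}
\partial_tw+Aw+\PP\dv F=0,\qquad F\triangleq2\bar u\odot w+w\otimes w+\cR.
\end{equation}
For a real diagonal matrix $S$ let $Q_S\triangleq-\PP\dv(S\delta_0)$, so that $\hat Q_S=-i\PP(\xi)S\xi$.

\subsection{The linearization at one packet}
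For $0\le\rho\le1$ let $\cU_\rho(t,\tau)$ be the propagator of
\begin{equation}\label{frozen}
\partial_tw+Aw+2\rho\,\PP\dv(V\odot w)=0,
\end{equation}
acting on vector fields on $\T_R^d$ that need not be divergence-free. The following is proved in Appendix \ref{AppA}.

\begin{prop}\label{kolm}
There are constants $0<\Lambda_1<\Lambda$, $c>0$ and a set $\Sigma\subset\mathbb R^d$, depending only on $d$ and $\beta$, with the following properties. Let $\Pi\triangleq\mathbf 1_\Sigma(D)$.
\begin{enumerate}
\item[(a)] For $0\le\tau<t\le T$ and $\varsigma\in\{0,2\beta-1\}$,
\[
\|\cU_\rho(t,\tau)f\|_{H^{-m}}\lessapprox(t-\tau)^{-\frac\varsigma{2\beta}}e^{\Lambda(\Gamma(t)-\Gamma(\tau))}\|f\|_{H^{-m-\varsigma}}.
\]
The same holds for $(1-\Pi)\cU_\rho$ with $\Lambda_1$ in place of $\Lambda$.
\item[(b)] If $\xi\in\Sigma$, $z\in\mathbb C^d$ and $\xi\cdot z=0$, then $|z_d|^2-|z_1|^2+|\xi|^{2\beta}|z|^2\ge c|z|^2$.
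\item[(c)] For each $\delta>0$ there is $t_*\ge1$ such that, for large $M$, we have $\|\cU_1(t_*,t_0)Q_S\|_{H^{-m}}\ge e^{-\delta M}GX$ whenever
\begin{equation}\label{cone}
|S|\le X,\qquad S_{dd}-S_{11}\ge e^{-\sqrt M}X.
\end{equation}
\end{enumerate}
\end{prop}

We transfer these bounds to the modulated flow $U=aV$.

\begin{lemm}\label{mod}
Let $t'\le T$, and let $w\in C([t_0,t'];H^{-m})$ solve $\partial_tw+Aw+2\PP\dv(U\odot w)=f$ with
\[
\|w(t_0)\|_{H^{-m}}\lesssim X,\qquad\int_{t_0}^{t'}e^{-\Lambda\Gamma}\|f\|_{H^{-m}}\,dt\le X/J.
\]
Then, on $[t_0,t']$,
\[
\|w\|_{H^{-m}}\lessapprox Xe^{\Lambda\Gamma},\qquad\|(1-\Pi)w\|_{H^{-m}}\lessapprox J^{-1/2}XG.
\]
If also $t'=T$ and $\|w(t_0)-Q_S\|_{H^{-m}}\le X/J$ with $S$ as in \eqref{cone}, then $\sup_{[1,T]}\|w\|_{H^{-m}}\ge J^{-1/4}XG$.
\end{lemm}

\begin{proof}
Take $\psi\in C_c^\infty(-1,1)$ with $\sum_j\psi(\cdot-j)=1$, and put $\psi_j\triangleq\psi(Ja-j)$ for $0\le j\le J$. This is a partition of unity with bounded overlap and bounded derivatives, and $\psi_J(0)=1$. By duality with $H^m$,
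\[
\|w\|_{H^{-m}}^2\sim\sum_j\|\psi_jw\|^2_{H^{-m}},\qquad\sum_j\|(Ja-j)\psi_jw\|_{H^{-m}}^2\lesssim\|w\|^2_{H^{-m}}.
\]
From \eqref{fejer} we have $\|(K\nabla)^n\nabla\psi_j\|_{L^2}\lesssim J^{n+1}K^{d/2-1}$. Cauchy--Schwarz against $\la K\eta\ra^{-d}$ gives
\begin{equation}\label{psi}
\|\la\eta\ra^{2m}\widehat{\nabla\psi_j}\|_{L^1}\lesssim J^{2m+d+1}K^{-1}\le J^{-2}.
\end{equation}
The field $\psi_jw$ solves \eqref{frozen} with $\rho=j/J$ and right-hand side $\psi_jf+f_j$, where
\[
f_j=[A,\psi_j]w+2[\PP\dv,\psi_j](U\odot w)-2J^{-1}\PP\dv\big(V\odot(Ja-j)\psi_jw\big).
\]
By \eqref{psi} and Lemma \ref{comm}, $(\sum_j\|f_j\|^2_{H^{-m-2\beta+1}})^{1/2}\lesssim MJ^{-1}\|w\|_{H^{-m}}$.

Write $\psi_jw=\cU_{j/J}(t,t_0)\psi_jw(t_0)+z_j$ and $D\triangleq\sup_{[t_0,t']}e^{-\Lambda\Gamma}\|w\|_{H^{-m}}$. Proposition \ref{kolm}(a) and Minkowski's inequality give
\[
\Big(\sum_j\|z_j(t)\|^2_{H^{-m}}\Big)^{1/2}\lessapprox J^{-1}(X+D)e^{\Lambda\Gamma(t)}.
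\]
Hence $D\lessapprox X+D/J$, and so $D\lessapprox X$. Summing over $j$ with Cauchy--Schwarz, and using \eqref{par},
\[
\|(1-\Pi)w\|_{H^{-m}}\lessapprox J^{1/2}(e^{\Lambda_1M}+G/J)X\lesssim J^{-1/2}XG.
\]
Finally, $\psi_J\delta_0=\delta_0$, so $\psi_JQ_S-Q_S=[\PP\dv,\psi_J](S\delta_0)$. Under the last hypothesis, \eqref{psi} and Lemma \ref{comm} thus give $\|\psi_Jw(t_0)-Q_S\|_{H^{-m}}\lesssim X/J$. It follows that
\[
\|\psi_Jw(t)-\cU_1(t,t_0)Q_S\|_{H^{-m}}\lessapprox XG/J.
\]
Now apply Proposition \ref{kolm}(c) with a fixed $\delta$ so small that $e^{\delta M}\le J^{1/5}$.
\end{proof}

\subsection{One step of the cascade}
We first record a Duhamel inequality for admissible solutions of \eqref{weq}. Given a starting time $t_-$, put
\[
\Omega(t,\xi)\triangleq\la r\xi\ra^m\la(r-r_{t_-})\xi\ra^m,\qquad\cX(t)\triangleq\sup_{\xi\ne0}|\xi|^{-1}\la r\xi\ra\,\Omega\,|\hat w|.
\]
Since $r_t-r_\tau\le r_{t-\tau}$, we have $\Omega(t,\xi)\le\la r_{t-\tau}\xi\ra^{2m}\Omega(\tau,\xi)$. Consequently
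\begin{equation}\label{duh}
\cX(t)\lesssim\cX(t_-)+\int_{t_-}^t(1-\tau/t)^{-\frac1{2\beta}}\|\Omega\hat F(\tau)\|_{L^\infty}\,d\tau.
\end{equation}
Moreover $\Omega|\hat w|\le\cX/r$ and $\|\hat w\|_{L^1}\lesssim\cX r^{-d-1}$. The weight $\Omega$ is submultiplicative and doubling in $\xi$. With Proposition \ref{principal}(b) we get, for any field $h$,
\begin{equation}\label{duh2}
\|\Omega\,\widehat{h\odot w}\|_{L^\infty}\lesssim\frac{\cX}r\|\la r\xi\ra^{2m}\hat h\|_{L^1},\qquad\|\Omega(\widehat{w\otimes w}+\hat\cR)\|_{L^\infty}\lesssim\frac{r^{-\gamma}\cX^2+G^{-3}r^\gamma}t.
\end{equation}

\begin{defi}
An admissible field $w$ is a \emph{signal of size $X$} if $|\hat w(\xi)|\le X|\xi|\la r_{t_0}\xi\ra^{-m-1}$ for all $\xi$, and there is a real diagonal $S$ satisfying \eqref{cone} such that
\[
|\hat w(\xi)-\hat Q_S(\xi)|\le K^{-1/6}X|\xi|\qquad\text{for }|\xi|\le K.
\]
We put $X_*\triangleq L^\gamma G^{-2}\sim G^{-3/2}$ and $\mathcal I\triangleq[K^{-2}X_*,K^2X_*]$.
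\end{defi}

\begin{prop}\label{step}
There is a constant $C_0$ such that the following holds for large $M$. Suppose that in frame $k$ the field $w(t_0)$ is a signal of size $X\in\mathcal I$. Then \eqref{weq} has an admissible solution on $[t_0,T]$, and
\begin{equation}\label{wb}
|\hat w(t,\xi)|\le C_Mr^\gamma|\xi|\la r\xi\ra^{-m-1}.
\end{equation}
The number $\sigma\triangleq\|w\|_{L^2([t_1,T]\times\T_R^d)}$ satisfies
\begin{equation}\label{sigma}
K^{-1/4}XG\le\sigma\le K^{1/4}XG.
\end{equation}
In frame $k-1$, the field $w(t_0)$ is a signal of size $X'\triangleq M^{C_0}L^{-\gamma}\sigma^2$.
\end{prop}

\begin{proof}
The solution $\bar u+w$ of \eqref{NS} exists and stays admissible as long as it is bounded, so a priori estimates suffice. By \eqref{par},
\[
XL^\gamma\le K^{-1},\qquad XG\le K^{-2},\qquad G^{-3}\le X/K.
\]
The definition of a signal gives $\|w(t_0)\|_{H^{-m}}\lesssim X$ and $\|w(t_0)-Q_S\|_{H^{-m}}\le X/J$. We shall use Lemma \ref{mod} with
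\[
f=-\PP\dv F',\qquad F'\triangleq F-2U\odot w=2b\odot w+w\otimes w+\cR.
\]

\textbf{Step 1: the initial layer.} Take $t_-=t_0$, so that $\cX(t_0)\le X$. By \eqref{duh}, \eqref{duh2} and Proposition \ref{principal}(c), the supremum $\bar\cX$ of $\cX$ over $[t_0,t]$, $t\le t_1$, obeys
\[
\bar\cX\lesssim X+\big(Mt_1^{1-\frac1{2\beta}}+K^{-1/5}\log L\big)\bar\cX+L^\gamma\bar\cX^2+G^{-3}.
\]
The bracket is $O(1/M)$. A continuity argument gives $\cX\lesssim X$ on $[t_0,t_1]$. Since $\|f\|_{H^{-m}}\lesssim\|\hat F'\|_{L^\infty}$, the same estimates give
\begin{equation}\label{layer}
|\hat w(t_1,\xi)|\lessapprox X|\xi|\la\xi\ra^{-2m-1},\qquad\int_{t_0}^{t_1}\|f\|_{H^{-m}}\,dt\lessapprox K^{-1/5}X.
\end{equation}
In particular $\|w(t_1)\|_{H^m}\lessapprox X$.

\textbf{Step 2: amplification.} On $[t_1,T]$ we have $r^{\pm1}\lessapprox1$. Assume that $\|w\|_{H^m}\le JXe^{\Lambda\Gamma}$ on $[t_1,t']$. Then $\|w\|_{H^m}\le K^{-1}$ there, and
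\begin{equation}\label{Fprime}
\|F'\|_{H^m}\lessapprox K^{-1/5}\|w\|_{H^m}+G^{-3}.
\end{equation}
As $J\le K^{1/25}$, \eqref{layer} and \eqref{Fprime} show that Lemma \ref{mod} applies on $[t_0,t']$. The $H^m$ energy estimate reads
\[
\tfrac12\tfrac d{dt}\|w\|_{H^m}^2+\|A^{1/2}w\|^2_{H^m}\le M^C(\|w\|_{H^m}+G^{-3})\|w\|_{H^{m+1}}.
\]
Interpolation between $H^{-m}$ and $H^{m+\beta}$ yields
\begin{equation}\label{smooth}
\tfrac d{dt}\|w\|^2_{H^m}\le M^C(\|w\|^2_{H^{-m}}+G^{-6}).
\end{equation}
Hence $\|w\|_{H^m}\lessapprox Xe^{\Lambda\Gamma}$, which improves the assumption. So this bound holds up to $T$, and $\sigma\lessapprox XG$.

Inequality \eqref{smooth} also gives $\sup_{[t_1,T]}\|w\|_{H^m}\lessapprox X+\sigma$. Combining this with the lower bound of Lemma \ref{mod}, we obtain
\begin{equation}\label{sup}
J^{-1/4}XG\le\sup_{[t_1,T]}\|w\|_{H^m}\lessapprox\sigma.
\end{equation}
This proves \eqref{sigma}. With \eqref{par} it also gives $X\le\sigma^2/K$. Furthermore,
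\begin{equation}\label{bad}
\int_{t_1}^T\|(1-\Pi)w\|_{L^2}^2\,dt\le\int_{t_1}^T\|(1-\Pi)w\|_{H^{-m}}\|w\|_{H^m}\,dt\lessapprox J^{-1/4}\sigma^2.
\end{equation}

\textbf{Step 3: small horizontal frequencies.} We show that these have size $\sigma^2$ rather than $\sigma$. Let
\[
\theta(t)\triangleq M^3\big(1-e^{-t}-(1-e^{-T})t/T\big),\qquad\varpi(t,\xi)\triangleq\la\xi\ra^me^{-\theta(t)|\xi_h|}.
\]
Then $0\le\theta\le M^3$ on $[0,T]$, and $\theta(T)=0$. As $M^3=r_T$, Young's inequality gives
\begin{equation}\label{ker}
\frac{\varpi(t,\xi)}{\varpi(\tau,\xi)}e^{-(t-\tau)|\xi|^{2\beta}}\lesssim\exp\Big(-M^2|\xi_h|\int_\tau^t\mu-\tfrac12(t-\tau)|\xi|^{2\beta}\Big),\qquad\tau\le t\le T.
\end{equation}
Let $Y$ and $Y_d$ be the suprema of $\varpi|\hat w|$ and $\varpi|\hat w_d|$ over $t\in[t_1,T]$ and all $\xi$. If $|\eta_h|\le M^{-3}$, then $\varpi(t,\xi)\lesssim\la\eta\ra^m\varpi(t,\xi-\eta)$. Since $U_d=0$, it follows that
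\[
\varpi|\widehat{U\odot w}|\lesssim\mu Y,\qquad\varpi|\widehat{U\odot w}\,e_d|\lesssim\mu Y_d.
\]
The part of $b$ with $|\eta_h|\le M^{-3}$ is treated in the same way. The rest of $b$ has $H^m$ norm $\lessapprox G^{-3}$ by Proposition \ref{principal}(b). For that part, and for $w\otimes w$, we use $\la\xi\ra^m|\widehat{h\odot w}|\lesssim\|h\|_{H^m}\|w\|_{H^m}$. Thus
\[
\varpi\big(|\widehat{b\odot w}|+|\hat\cR|\big)\lessapprox K^{-1/5}Y+G^{-3},\qquad\varpi|\widehat{w\otimes w}|\lessapprox\sigma^2.
\]
The integrals in $\tau$ of the right side of \eqref{ker} against $|\xi_h|\mu$, $|\xi|\mu$ and $|\xi|$ are $O(M^{-2})$, $O(M)$ and $O(T)$, respectively. Duhamel's formula from $t_1$, with \eqref{struct} and \eqref{layer}, therefore gives
\begin{align*}
Y_d&\le CM^{-2}Y+M^C(K^{-1/5}Y+\sigma^2),\\
Y&\le CMY_d+CM^{-2}Y+M^C(K^{-1/5}Y+\sigma^2).
\end{align*}
Inserting the first line in the second, we get $Y\lessapprox\sigma^2$, and hence $\varpi|\hat F|\lessapprox\sigma^2$. In particular, on $[t_1,T]$,
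\begin{equation}\label{slow}
|\hat w|+|\hat F|\lessapprox\sigma^2,\qquad|\widehat{b\odot w}|+|\hat\cR|\lessapprox K^{-1/5}\sigma^2\qquad\text{if }|\xi_h|\le M^{-3}.
\end{equation}
For $|\xi|\le M^{-3}$, Duhamel's formula, \eqref{layer} and \eqref{slow} give $|\hat w|\lessapprox\sigma^2|\xi|$. For the other $\xi$ we use the bound on $Y$. Together with Step 1 this proves \eqref{wb}. Since $\theta(T)=0$, it also proves
\begin{equation}\label{out1}
|\hat w(T,\xi)|\lessapprox\sigma^2|\xi|\la r_T\xi\ra^{-m-1}.
\end{equation}

\textbf{Step 4: the new stress.} Let $S'\triangleq\int_{t_1}^T\int F\,dx\,dt$. It is diagonal by the reflection symmetries, and $|S'|\lessapprox\sigma^2$. In this step $\equiv$ denotes equality up to an error $\lessapprox K^{-1/5}\sigma^2$, and $\la\cdot,\cdot\ra$ is the $L^2$ pairing. By \eqref{slow},
\begin{equation}\label{aniso}
S'_{dd}-S'_{11}\equiv\int_{t_1}^T\big(\|w_d\|^2_{L^2}-\|w_1\|_{L^2}^2-2\la w,U\ra\big)dt.
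\end{equation}
Testing \eqref{weq} against $U$ and using $\partial_tU=-U$, we find
\[
\tfrac d{dt}\la w,U\ra+\la w,U\ra+\la w,AU\ra=\la F,\nabla\PP U\ra.
\]
The Fourier transforms of $AU-U$ and $\nabla\PP U-\nabla U$ are $O(K^{-1}|\hat U|)$. By \eqref{slow} we may therefore replace $AU$ and $\PP U$ by $U$. Moreover $\la2U\odot w,\nabla U\ra=\frac12\int w_1\partial_1(U_1^2)\equiv0$, because $U_1^2$ has horizontal frequencies $O(1/K)$. Hence
\[
\tfrac d{dt}\la w,U\ra+2\la w,U\ra\equiv\la w\otimes w,\nabla U\ra.
\]
On the other hand, the energy identity and \eqref{sup} give
\[
\tfrac12\tfrac d{dt}\|w\|_{L^2}^2+\|A^{1/2}w\|^2_{L^2}=-\la w\otimes w,\nabla\bar u\ra+\la\cR,\nabla w\ra\equiv-\la w\otimes w,\nabla U\ra.
\]
We add the two relations and integrate over $[t_1,T]$. The boundary terms at $t_1$ are $\lessapprox X\le\sigma^2/K$, and $|\la w,U\ra(T)|\lessapprox e^{-T}\sigma^2$. So
\[
-2\int_{t_1}^T\la w,U\ra\,dt\equiv\tfrac12\|w(T)\|_{L^2}^2+\int_{t_1}^T\|A^{1/2}w\|^2_{L^2}\,dt.
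\]
Insert this in \eqref{aniso}. The form $|\hat w_d|^2-|\hat w_1|^2+|\xi|^{2\beta}|\hat w|^2$ is at least $c|\hat w|^2$ on $\Sigma$ by Proposition \ref{kolm}(b), and at least $-|\hat w|^2$ elsewhere. In view of \eqref{bad},
\begin{equation}\label{out2}
S'_{dd}-S'_{11}\ge\tfrac c2\sigma^2.
\end{equation}

\textbf{Step 5: the output is a point stress.} Let $|\xi|\le K/L$. We claim that
\begin{equation}\label{cont}
|\hat F(t,\xi)-\hat F(t,0)|\lessapprox K^{-1/5}\sigma^2,\qquad t_1\le t\le T.
\end{equation}
For $b\odot w$ and $\cR$ this is contained in \eqref{slow}. For $U\odot w$ the difference is $\lessapprox K|\xi|\sigma^2$, by \eqref{fejer} and \eqref{slow}. For $w\otimes w$ it is at most $\|\varphi w\|_{L^2}\|w\|_{L^2}$, where $\varphi=e^{-i\xi\cdot x}-1$. Now
\[
(\partial_t+A)(\varphi w)=[A,\varphi]w+[\PP\dv,\varphi]F-\PP\dv(\varphi F).
\]
By Lemma \ref{comm}, the commutators have $L^2$ norm $\lessapprox|\xi|\sigma$. By \eqref{fejer} we have $\|\varphi a\|_{L^\infty}\lesssim K|\xi|$, so \eqref{Fprime} gives $\|\varphi F\|_{L^2}\lessapprox K^{-1/5}\sigma$. Duhamel's formula from $t_1$ yields $\|\varphi w\|_{L^2}\lessapprox K^{-1/5}\sigma$, and \eqref{cont} follows.

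Since $T|\xi|^{2\beta}\le K^{-1}$, we conclude from Duhamel's formula, \eqref{layer} and \eqref{cont} that
\begin{equation}\label{out3}
|\hat w(T,\xi)-\hat Q_{S'}(\xi)|\lessapprox K^{-1/5}\sigma^2|\xi|,\qquad|\xi|\le K/L.
\end{equation}
Finally, pass to frame $k-1$. If $C_0$ is large enough, \eqref{out1}, \eqref{out2} and \eqref{out3} show that $w(t_0)$ is a signal of size $X'$, with matrix $L^{-\gamma}S'$.
\end{proof}

\section{Construction of solutions with zero data}\label{S5}
In this section $p_0$, $\kappa$, $q$ and $E$ are as in Proposition \ref{P2}, and implicit constants do not depend on the frequency $N$. Since $\kappa-\beta<-1$, the embedding $B^{-1}_{p_0,\infty}\hookrightarrow E$ is compact.

\begin{defi}
A \emph{packet} is a sequence of real divergence-free fields $W_N$, defined for large $N\in\mathbb N$, with frequencies in $\{N/2\le|\xi|\le2N\}$ and with $\|W_N\|_{L^p}\lesssim N^{\beta+\kappa(1-2/p)}$ for $1\le p\le\infty$. We put
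\[
W_N(t)\triangleq e^{-tA}W_N,\qquad Z_N(t)\triangleq\PP\dv\int_t^\infty W_N(\tau)\otimes W_N(\tau)\,d\tau.
\]
\end{defi}

By Bernstein's inequality and Lemma \ref{heat},
\begin{equation}\label{Z}
\|Z_N(t)\|_{L^p}\lesssim N^{1+2\kappa(1-1/p)}e^{-cN^{2\beta}t},\qquad\|Z_N(t)\|_{B^{-1}_{p_0,\infty}}\lesssim e^{-cN^{2\beta}t}.
\end{equation}

\begin{lemm}\label{packets}
Let $v$ be smooth, divergence-free and of mean zero, and let $\varepsilon>0$. There are $v_1,\dots,v_{l_0}\in E$ and packets $W^1_N,\dots,W_N^{l_0}$ such that $\|v+\sum_lv_l\|_E\le\varepsilon$ and, for large $N$, $\|Z^l_N(0)-v_l\|_E\le\varepsilon/l_0$.
\end{lemm}

\begin{proof}
The field $-v$ is the divergence of the symmetric tensor $-(\nabla+\nabla^{\top})\Delta^{-1}v$. Write this tensor as $\sum_e\nu_e\,e\otimes e$, where $e$ runs over the vectors $e_i$ and $e_i+e_j$, $i<j$. After adding constants, the smooth functions $\nu_e$ are positive.

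If $p_0=\infty$, approximate $\nu_e$ uniformly by squares of real trigonometric polynomials. If $p_0=1$, approximate it weakly by finite sums of positive point masses. The map $\nu\mapsto\PP\dv(\nu\,e\otimes e)$ is bounded from $L^\infty$, respectively from measures, into $B^{-1}_{p_0,\infty}$. By the compact embedding we obtain $\|v+\sum_lv_l\|_E\le\varepsilon$, with each $v_l$ of the form $\PP\dv(\nu\,e\otimes e)$, where $\nu$ is such a square or a point mass.

Fix $l$, and choose $\bar e\in\mathbb Z^d$ orthogonal to $e$ with $1\le|\bar e|\le\sqrt2$. If $p_0=\infty$, let $\alpha_N$ be the trigonometric polynomial whose square is $\nu$. If $p_0=1$, let $\alpha_N$ be the Fej\'er kernel of degree $\lfloor hN^{2\kappa/d}\rfloor$ centred at the point mass and normalized by $\int\alpha_N^2=\int d\nu$, where $h>0$ is small. In that case $\alpha_N^2\to\nu$ weakly. In both cases
\[
W_N\triangleq2|N\bar e|^\beta\,\PP\big(\alpha_N\cos(N\bar e\cdot x)\,e\big)
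\]
is a packet. Compare the symbol of $e^{-tA}\PP$ with its value at $\pm N\bar e$. This gives
\[
W_N(t)=2|N\bar e|^\beta e^{-t|N\bar e|^{2\beta}}\alpha_N\cos(N\bar e\cdot x)\,e+O(h)\qquad\text{in }L^2(0,\infty;L^{2p_0})
\]
for large $N$, with a constant independent of $h$. Here we use Plancherel's theorem if $p_0=1$, and the bounded number of modes if $p_0=\infty$. Hence
\[
\int_0^\infty W_N\otimes W_N\,dt=\alpha_N^2\big(1+\cos(2N\bar e\cdot x)\big)e\otimes e+O(h)\qquad\text{in }L^{p_0}.
\]
The oscillating term tends weakly to zero. So $\limsup_N\|Z_N(0)-v_l\|_E\le Ch$, and we take $h$ small.
\end{proof}

\begin{lemm}\label{kick}
Let $u$ be a smooth solution on $[0,1]\times\T^d$ and let $W_N$ be a packet. For large $N$ there is a smooth solution $u_N=u+W_N(t)+Z_N+z_N$ on $[0,1]\times\T^d$ such that $z_N\to0$ in $C([0,1];E)$ and $u_N\to u$ in $C^\infty_{\rm loc}((0,1]\times\T^d)$. If $p_0=\infty$, then also $u_N\to u$ in $L^\rho_tL^\infty_x$ for all $\rho<2$.
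\end{lemm}

\begin{proof}
Choose $p\ge2p_0$ and $\delta>0$ with
\[
\kappa(1-\tfrac2p)<\delta<\min\big\{\beta-1-\tfrac dp,\ \tfrac12(\beta-1-\kappa)\big\}.
\]
For $p_0=\infty$ take $p=\infty$. For $p_0=1$ take $p$ slightly larger than $2$; this works because $\beta-1-\frac dp\ge(\beta-1)(1-\frac2p)$. Define $\varrho>2$ by $2\beta/\varrho=\beta-\delta$. Then $t^{-(1+d/p)/2\beta}\in L^\varrho(0,1)$, so Lemma \ref{heat} gives
\begin{equation}\label{bil}
\|\cB(f,h)\|_{L^\varrho L^p}\lesssim\|f\odot h\|_{L^1L^{p/2}}\le\|f\|_{L^{\varrho'}L^p}\|h\|_{L^\varrho L^p}.
\end{equation}
We drop the index $N$, write $W$ for $W_N(t)$, and set $y=Z+z$. Since $\partial_tZ=-\PP\dv(W\otimes W)$, it suffices to solve
\[
y=Z-\int_0^te^{-(t-\tau)A}AZ\,d\tau+2\cB(W,u)+2\cB(u,y)+2\cB(W,y)+\cB(y,y).
\]
We have $\|W\|_{L^{\varrho'}L^p}\lesssim N^{\kappa(1-2/p)-\delta}$, and \eqref{Z} gives $\|Z\|_{L^\varrho L^p}\lesssim N^{1+\kappa-\beta+2\delta}$. Both exponents are negative. The integral term obeys the bound for $Z$ up to a factor $\log N$, since $\|e^{-tA}AZ\|_{L^p}\lesssim\min\{N^{2\beta},t^{-1}\}\|Z\|_{L^p}$. The operator $I-2\cB(u,\cdot)$ is invertible on $L^\varrho L^p$, because $\cB(u,\cdot)$ is a Volterra operator with kernel $O((t-\tau)^{-1/2\beta})$.

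By \eqref{bil} and the contraction principle there is a solution with $\|y\|_{L^\varrho L^p}\to0$. As $2\beta/\varrho+d/p<2\beta-1$, the solution $u_N$ is smooth. Every time interval contains times $\tau_N$ at which $\|(u_N-u)(\tau_N)\|_{L^p}\to0$, so the local theory gives convergence in $C^\infty_{\rm loc}$. If $p_0=\infty$, then $W\to0$ in $L^\rho L^\infty$ for $\rho<2$, which gives the last assertion.

It remains to estimate $z=y-Z$. The products inside the four terms $\cB$ tend to zero in $L^1L^{p_0}$. So these terms tend to zero in $L^\infty B^{-1}_{p_0,\infty}$. Finally, \eqref{Z} gives $\|AZ\|_{L^1E}\lesssim N^{1+\kappa-\beta}\to0$.
\end{proof}

\begin{prop}\label{iter}
Let $u$ be a smooth mean-zero solution on $[0,1]\times\T^d$, and let $\varepsilon>0$ and $k\ge2$. There is another such solution $\tilde u$ with
\[
\|\tilde u(0)\|_E\le7\varepsilon,\qquad\|\tilde u-u\|_{C([0,1];E)}\le\|u(0)\|_E+7\varepsilon,\qquad\|\tilde u-u\|_{C^k([1/k,1]\times\T^d)}\le\varepsilon.
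\]
If $p_0=\infty$, we may also require $\|\tilde u-u\|_{L^{2-1/k}L^\infty}\le\varepsilon$.
\end{prop}

\begin{proof}
Apply Lemma \ref{packets} to $v=u(0)$, and let $n$ be large. We use Lemma \ref{kick} $nl_0$ times in succession, with the packets $n^{-1/2}W^l_N$, letting $l$ run $n$ times through $1,\dots,l_0$. The $j$-th application adds terms $n^{-1/2}W_j(t)+n^{-1}Z_j(t)+z_j(t)$, with index $l(j)$.

By \eqref{Z}, we can choose in turn frequencies $N_j\ge100N_{j-1}$ and times $1=\tau_0>\tau_1>\cdots>0$ so that
\[
\|Z_j(t)\|_E\le\varepsilon/l_0\quad(t\ge\tau_{j-1}),\qquad\|Z_j(t)-v_{l(j)}\|_E\le2\varepsilon/l_0\quad(t\le\tau_j).
\]
Taking each $N_j$ large enough, we also ensure $\sum_j\|z_j\|_{C([0,1];E)}\le\varepsilon$ and the required bounds in $C^k$ and $L^{2-1/k}L^\infty$.

The waves $W_j$ occupy disjoint dyadic blocks, so their total contribution in $E$ is at most $Cn^{1/q-1/2}$. At any time, every index $j$ except at most one satisfies one of the two displayed estimates, and the second estimate applies to an initial segment of indices. If this segment contains $i$ complete rounds, then
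\[
\Big\|n^{-1}\sum_jZ_j(t)+\frac in\,u(0)\Big\|_E\le3\varepsilon+\frac Cn.
\]
At $t=0$ we have $i=n$. The constants $C$ do not depend on $n$, and $q>2$. So the result follows for large $n$.
\end{proof}

\section{Proof of the main results}\label{S6}
\begin{proof}[\textbf{Proof of Proposition \ref{P1}}]
Fix $M$ large. Proposition \ref{step} gives $X'/X_*=M^{C_0}(\sigma/X_*G)^2$, so
\begin{equation}\label{quad}
K^{-1}(X/X_*)^2\le X'/X_*\le K(X/X_*)^2.
\end{equation}

\textbf{Shooting.} Let $n>k_0$ and $x\in\mathcal I$. In frame $n$ prescribe
\[
w(t_0)=\mathbf 1_{|D|\le K}Q_S,\qquad S=\tfrac x2e_d\otimes e_d.
\]
This is a signal of size $X_n(x)\triangleq x$.

Suppose that $I_k\subset\mathcal I$ is a closed interval and that $X_k:I_k\to\mathcal I$ is continuous and onto. Suppose also that, for $x\in I_k$, the solution reaches frame $k$ as a signal of size $X_k(x)$. Proposition \ref{step} defines $\sigma_k(x)$ and $X_{k-1}(x)=M^{C_0}L^{-\gamma}\sigma_k(x)^2$. Both are continuous in $x$, by continuous dependence on the data. By \eqref{quad}, $X_{k-1}$ takes values on both sides of $\mathcal I$. So it maps some closed subinterval $I_{k-1}\subset I_k$ onto $\mathcal I$.

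By induction we reach $k=k_0$. By \eqref{sigma}, the range of $\sigma_{k_0}$ contains $[X_*G,2X_*G]$. Given $\bar\sigma$ in this interval, we thus obtain a solution $w^n$ with $\sigma_{k_0}=\bar\sigma$. It satisfies the scale invariant bound \eqref{wb} up to time $T$ in frame $k_0$.

\textbf{Large times.} In frame $k_0$ use \eqref{duh} and \eqref{duh2} with $t_-=T$, together with Proposition \ref{principal}(c) and \eqref{out1}. As $\gamma>0$, the supremum $y$ of $r^{-\gamma}\cX$ over $[T,t]$ satisfies
\[
y\lesssim M^C\bar\sigma^2+K^{-1/5}y+y^2+G^{-3}.
\]
Hence $y$ stays small. So $w^n$ is global, and \eqref{wb} persists.

\textbf{The limit.} The solutions $\bar u+w^n$ start at times tending to $0$. They are uniformly bounded on compact subsets of $(0,\infty)\times\T^d$. By parabolic smoothing, a subsequence converges in $C^\infty_{\rm loc}$ to a solution $u=\bar u+w$, where $w$ satisfies \eqref{wb} and $\sigma_{k_0}=\bar\sigma$. Different values of $\bar\sigma$ therefore give different solutions. By \eqref{wb} and Proposition \ref{principal}(a), all of them satisfy
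\begin{equation}\label{ub}
\lim_{t\to0}\hat u(t,\xi)=\hat u_0(\xi),\qquad|\hat u|+|\hat{\bar u}|\le C_M|\xi|^{1-\gamma}\la r\xi\ra^{-2\beta-2}.
\end{equation}
In particular $u\in L^2((0,\infty)\times\T^d)$, and $u=e^{-tA}u_0+\cB(u,u)$.

\textbf{From $L^2$ to $L^1$.} Let $s_p=1-2\beta+\frac dp$, and let $\mathcal Z_p$ be the space of mean-zero fields on $(0,\infty)\times\T^d$ with
\[
\sup_j2^{js_p}\big(\|\Delta_jf\|_{L^\infty L^p}+2^{2\beta j}\|\Delta_jf\|_{L^1L^p}\big)<\infty.
\]
These spaces increase with $p$. We have $g\in\mathcal Z_1$ by \eqref{fejer}, and $u,\bar u\in\mathcal Z_2$ by \eqref{ub}. Let $1\le\tilde p\le p\le2$ with $\frac1{p_1}\triangleq\frac1{\tilde p}-\frac1p\le\frac1{2d}$. We claim that
\begin{equation}\label{bony}
\|\Delta_j(f\otimes f)\|_{L^1L^{\tilde p}}\lesssim2^{-j(1+s_{\tilde p})}\|f\|^2_{\mathcal Z_p}.
\end{equation}
For the paraproducts in Bony's decomposition, put the high-frequency factor in $L^1L^p$ and the low-frequency factor in $L^\infty L^{p_1}$. Since $s_{p_1}<0$, this gives $2^{-j(1+d/p)}2^{-js_{p_1}}$, as required. The remainder has $L^1L^1$ norm at most
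\[
C\sum_{l\ge j-C}\|\Delta_lf\|^2_{L^2L^2}\lesssim2^{-j\gamma}\|f\|^2_{\mathcal Z_2},
\]
and Bernstein's inequality completes the proof of \eqref{bony}.

The multipliers $\chi_t$ are uniformly bounded on $L^{\tilde p}$. On the $j$-th block, the multiplier in \eqref{green} has norm $\lesssim\exp(-c|t-\tau|2^{2\beta j})$. So \eqref{bony} shows that $f\in\mathcal Z_p$ implies $\mathcal N(f,f),\cB(f,f)\in\mathcal Z_{\tilde p}$. Finitely many applications to $\bar u=g+\mathcal N(\bar u,\bar u)$ give $\bar u\in\mathcal Z_1$, and hence $\|u_0\|_{B^{s_1}_{1,\infty}}\le C_M$. The same argument applied to $u=e^{-tA}u_0+\cB(u,u)$ gives $u\in\mathcal Z_1$.

On bounded subsets of $B^{s_1}_{1,\infty}$, convergence of each Fourier coefficient implies convergence in $B^{s'}_{1,1}$ for $s'<s_1$. Therefore $u\in C([0,\infty);B^{s'}_{1,1})$. For the same reason, Proposition \ref{principal}(a) gives $\|u_0\|_{B^s_{1,1}}<\varepsilon$ once $k_0$ is large.
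\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P2}}]
Start from the solution $u^2=e^{-t}\cos x_d\,e_1$. For $k\ge2$ obtain $u^{k+1}$ from $u^k$ by Proposition \ref{iter}, with $\varepsilon=2^{-k-1}$. The sequence converges in $C([0,1];E)$ and in $C^\infty_{\rm loc}((0,1]\times\T^d)$. If $p_0=\infty$, it also converges in $L^\rho L^\infty$ for all $\rho<2$. The limit $u$ is a solution with $u(0)=0$ and $\|u(1)\|_{L^\infty}\ge e^{-1}-\frac14>0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Suppose first that $p\ge2$ and \eqref{C2} fails. Then $B^{-\beta}_{\infty,q'}\hookrightarrow B^s_{p,q}$ for some $q'>2$. The solution of Proposition \ref{P2} and the zero solution have the same datum.

Next let $\beta<1+\frac d2$. If $p<2$, then $\bar s<1-2\beta+\frac dp$. So \eqref{C1} fails in all remaining cases, that is, $s+d-\frac dp<s_1$. We use Proposition \ref{P1} and the embedding $B^{s+d-d/p}_{1,1}\hookrightarrow B^s_{p,q}$.

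Finally let $\beta\ge1+\frac d2$. Then $\bar s\ge1-2\beta+\frac dp$, so \eqref{C2} fails, and only $p<2$ remains. We use Proposition \ref{P2} with $p_0=1$ and the embedding $B^{\kappa-\beta}_{1,q'}\hookrightarrow B^{\bar s+\kappa-d/2}_{p,q'}$, with $q'=q$ if $s=\bar s$. If $\beta>1+\frac d2$, take $\kappa=\frac d2$. If $\beta=1+\frac d2$, then $s<\bar s$ since \eqref{exc} is excluded, and we take $\kappa$ slightly below $\frac d2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
If $p<2$, the embedding into $B^{s-d/p+d/2}_{2,q}$ preserves the hypotheses. So let $p\ge2$. We choose norms $\mathcal Y_\tau$ on $(0,\tau)\times\T^d$ such that, uniformly in $\tau\le1$,
\begin{equation}\label{Y}
\|e^{-tA}f\|_{\mathcal Y_\tau}\lesssim\|f\|_{B^s_{p,q}},\qquad\|\cB(f,h)\|_{\mathcal Y_\tau}\le C_1\|f\|_{\mathcal Y_\tau}\|h\|_{\mathcal Y_\tau}.
\end{equation}
In each case the first estimate follows from Lemma \ref{heat}.

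\emph{Case $s>-\beta$.} By embedding we may lower $s$ and raise $p$ so that $-\beta<s<0$ and \eqref{C1} still holds. Take Kato's norm $\sup_{t<\tau}t^{-s/2\beta}\|f(t)\|_{L^p}$. The bilinear estimate follows from Lemma \ref{heat} and
\[
\int_0^t(t-t')^{-\frac{1+d/p}{2\beta}}(t')^{\frac s\beta}\,dt'\lesssim t^{\frac s{2\beta}},\qquad t\le1.
\]

\emph{Case $s=-\beta$, $q\le2$, $1+\frac dp<\beta$.} Take $\mathcal Y_\tau=L^2(0,\tau;L^p)$, and use $t^{-(1+d/p)/2\beta}\in L^2(0,1)$.

\emph{Case $s=-\beta$, $q\le2$, $1+\frac dp=\beta$.} Here $2<p<\infty$, as \eqref{exc} is excluded. Following Deng--Yao \cite{DY}, take $\mathcal Y_\tau=L^p(\T^d;L^2(0,\tau))$, which contains $L^2(0,\tau;L^p)$. By Lemma \ref{heat}, the $L^2_t$ norm of the kernel of $e^{-tA}\PP\dv$ at the point $x$ is $\lesssim|x|^{\beta-1-d}$. Hence
\[
\|\cB(f,h)\|_{L^2_t}\lesssim|x|^{\beta-1-d}*\big(\|f\|_{L^2_t}\|h\|_{L^2_t}\big).
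\]
The Hardy--Littlewood--Sobolev inequality from $L^{p/2}$ to $L^p$ gives \eqref{Y}.

Let $u^{(1)},u^{(2)}$ be two solutions with datum $u_0$. For smooth $f$, the norm $\|f\|_{\mathcal Y_\tau}$ is continuous in $\tau$ and tends to $0$ with $\tau$. The smooth fields $u^{(i)}(\delta)$ converge to $u_0$ in $B^s_{p,q}$ as $\delta\to0$. So there is $\tau>0$ such that $\|e^{-tA}u^{(i)}(\delta)\|_{\mathcal Y_\tau}\le\frac1{8C_1}$ for all small $\delta$. A continuity argument gives $\|u^{(i)}(\delta+\cdot)\|_{\mathcal Y_\tau}\le\frac1{4C_1}$. Then \eqref{Y} yields
\[
\|(u^{(1)}-u^{(2)})(\delta+\cdot)\|_{\mathcal Y_\tau}\lesssim\|u^{(1)}(\delta)-u^{(2)}(\delta)\|_{B^s_{p,q}}\underset{\delta\to0}{\longrightarrow}0.
\]
The solutions agree on $(0,\tau)$, and afterwards by uniqueness of smooth solutions.
\end{proof}

\appendix
\section{The linearized Kolmogorov flow}\label{AppA}
We prove Proposition \ref{kolm}. The tridiagonal reduction is that of Meshalkin--Sinai \cite{MS}. The indefinite form used below is the classical difference of enstrophy and energy; see for instance \cite{LX}.

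\subsection{Reduction to a Jacobi matrix}
Equation \eqref{frozen} decouples over the \emph{chains} $\xi^n=(\xi_h,\alpha+n)$, $n\in\mathbb Z$, where $|\alpha|\le\frac12$. If $w$ is divergence-free, eliminating the pressure gives
\begin{equation}\label{OS}
(\partial_t+A)\Delta w_d+\rho\mu\cos x_d\,\partial_1(\Delta+1)w_d=0.
\end{equation}
On a chain with $\xi_h\ne0$ put
\[
q_n\triangleq1-|\xi^n|^{-2},\qquad y_n\triangleq|q_n|^{1/2}|\xi^n|^2\hat w_d(\xi^n),\qquad c_n\triangleq\tfrac12\xi_1|q_nq_{n+1}|^{1/2}.
\]
Let $\sD=\operatorname{diag}(|\xi^n|^{2\beta})$. Let $\sJ$ be diagonal, with $\sJ_n=-1$ if $q_n<0$ and $\sJ_n=1$ otherwise. Let $\sC$ be the symmetric matrix whose only non-zero entries are $\sC_{n,n+1}=\sC_{n+1,n}=c_n$. Then \eqref{OS} implies
\begin{equation}\label{ode}
\dot y+\sD y=\nu(t)\sB y,\qquad\sB\triangleq-i\sC\sJ,
\end{equation}
with $\nu=\rho\mu$. The operator $\sB$ is skew for the form $[y,z]\triangleq\sum_n\sJ_ny_n\bar z_n$. Its Hermitian part in $\ell^2$ has an entry of modulus $|c_n|$ at each sign change of $\sJ$, and no other entries.

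Let $\Lambda_0>0$ be given by $4\Lambda_0^2=0.265$. We claim that
\begin{equation}\label{num}
4c_n^2\le0.262<4\Lambda_0^2\qquad\text{at every sign change.}
\end{equation}
By symmetry we may assume $|\xi^n|<1\le|\xi^{n+1}|$. Write $|\xi^n|=x_1$ and $\alpha+n=x_1x_2$. Put $h=x_1^2+x_2^2$ and $z=|\xi^{n+1}|^2-1=x_1^2+2x_1x_2$. Then $0\le z\le\frac53h$, and
\[
4c_n^2\le(1-x_2^2)(1-x_1^2)\frac z{1+z}\le\Big(1-\frac h2\Big)^2\cdot\frac12\sqrt{\frac{5h}3}\le\frac8{25}\sqrt{\frac23}<0.262,
\]
the maximum over $0\le h\le2$ being at $h=\frac25$. This proves \eqref{num}.

Define
\[
\mathcal O\triangleq\{\xi^0:|\xi^0|<1<|\xi^{\pm1}|\},\qquad\mathcal K\triangleq\{\xi^0\in\mathcal O:c_0^2+c_{-1}^2\ge\Lambda_0^2\}.
\]
At the boundary of $\mathcal O$ at least one of $c_0,c_{-1}$ tends to zero. So $\mathcal K$ is compact, by \eqref{num}. A chain has at most two negative $q_n$. If there are two, they are adjacent, and the two sign changes involve disjoint pairs of indices. If there is one and $\xi^0\notin\mathcal O$, then $c_0c_{-1}=0$. Hence the Hermitian part of $\sB$ has norm at most $\Lambda_0$ outside $\mathcal K$, and
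\begin{equation}\label{outside}
|y(t)|\le\exp\Big(\Lambda_0\int_\tau^t\nu\Big)|y(\tau)|\qquad\text{if }\xi^0\notin\mathcal K.
\end{equation}

\subsection{The unstable eigenvalue}
Let $\xi^0\in\mathcal O$ with $\xi_1\ne0$, so that only $\sJ_0$ is negative. On sequences supported on odd $n$, the operator $\sB^2=-\sC\sJ\sC$ is self-adjoint, with quadratic form
\[
|(\sC y)_0|^2-\sum_{n\ne0}|(\sC y)_n|^2.
\]
It is a rank-one perturbation of $-\sC^2\le0$. Test the form on $y_{2j+1}=(-x)^jq_{2j+1}^{-1/2}$, $j\ge0$, with all other entries zero. The first term is a positive constant, while the sum is $O(1-x)$ as $x\uparrow1$. So there is exactly one positive eigenvalue $\lambda^2$. It is simple, $\lambda=\lambda(\xi^0)>0$ is continuous, and $\lambda^2\le c_0^2+c_{-1}^2$.

For $\xi^0=e_1/\sqrt3$ we have $q_0=-2$, $q_{\pm1}=\frac14$ and $q_{\pm2}=\frac{10}{13}$. Testing on $y_{\pm1}=1/\sqrt2$ gives
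\[
4\lambda^2\ge\tfrac13\big(1-\tfrac5{26}\big)=\tfrac7{26}>0.269.
\]
Therefore $\Lambda\triangleq\max_{\mathcal K}\lambda>\Lambda_0$. Rotating $\xi_h$ into the direction $e_1$ multiplies $\sC$ by $|\xi_h|/\xi_1$. Hence $\lambda\le\Lambda|\xi_1|/|\xi_h|$ on $\mathcal K$. With $\xi'=(\xi_2,\dots,\xi_{d-1})$ and a small $\epsilon_1>0$, we define
\[
\Sigma\triangleq\{\xi^0\in\mathcal K:|\xi'|\le\epsilon_1|\xi_h|\}+\mathbb Ze_d,\qquad\Lambda_1\triangleq\max\big\{\Lambda_0,\ \Lambda(1-\epsilon_1^2)^{1/2}\big\}.
\]

For the rest of this subsection $\xi^0\in\mathcal K$, and all bounds are uniform on $\mathcal K$. Let $\phi_o$ be a real unit eigenvector for $\lambda^2$, and put $\phi_e=\sB\phi_o/\lambda$ and $\phi_\pm=\phi_e\pm\phi_o$. Then $\sB\phi_\pm=\pm\lambda\phi_\pm$. Skewness gives $[\phi_e,\phi_e]=-1$, so $[\phi_\pm,\phi_\pm]=0$ and $[\phi_+,\phi_-]=-2$.

The operator $\sB+i\sC$ has only two non-zero entries. Conjugating $\sC$ by $e^{\epsilon_2|n|}$ changes it by $O(\epsilon_2)$. Hence, for a small $\epsilon_2>0$, the operators $\pm\lambda+i\sC$ are invertible in the norm $|y|_\sharp\triangleq|(e^{\epsilon_2|n|}y_n)|$. It follows that $|\phi_\pm|_\sharp\lesssim1$. For the same reason, solutions of \eqref{ode} with any $\nu\ge0$ satisfy
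\begin{equation}\label{sharp}
\tfrac d{dt}|y|_\sharp\le\tfrac\lambda2\nu|y|_\sharp+C\nu|y|.
\end{equation}

Decompose $y=h_+\phi_++h_-\phi_-+y^\perp$, where $h_\pm=h_\pm(y)\triangleq-\frac12[y,\phi_\mp]$. From $[y^\perp,\phi_e]=0$ and $[\phi_e,\phi_e]=-1$ we get $|y_0^\perp|^2\le(1-|\phi_{e,0}|^{-2})\sum_{n\ne0}|y_n^\perp|^2$. Thus
\begin{equation}\label{perp}
|y^\perp|^2\lesssim[y^\perp,y^\perp]=[y,y]+4\operatorname{Re}(h_+\bar h_-).
\end{equation}
Since $\sD_n\ge\sD_0$, solutions of \eqref{ode} satisfy
\begin{equation}\label{comp}
\tfrac d{dt}[y,y]\le-2\sD_0[y,y],\qquad\dot h_\pm=\pm\lambda\nu h_\pm-h_\pm(\sD y).
\end{equation}
The decay of $\phi_\mp$ gives $|h_\pm(\sD y)|\lesssim|y|$. By \eqref{perp} and \eqref{comp}, $|y(t)|\lesssim|y(\tau)|+|h_+(t)|+|h_-(t)|$. Gronwall's lemma now yields
\begin{equation}\label{inside}
|y(t)|\lesssim\exp\Big(C(t-\tau)+\lambda\int_\tau^t\nu\Big)|y(\tau)|.
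\end{equation}

\subsection{Proof of Proposition \ref{kolm}}
\textbf{Proof of (a).} Fix a chain, and let $\Lambda'=\Lambda$ if it lies in $\Sigma$ and $\Lambda'=\Lambda_1$ otherwise. Suppose first that $w$ is divergence-free and $\xi_h\ne0$. Outside $\mathcal K$ we use \eqref{outside}. In $\mathcal K$ we use \eqref{inside} up to time $\log M$; after that time $\int\mu\le1$, and $\sB$ is bounded. In all cases
\[
|y(t)|\lessapprox e^{\Lambda'(\Gamma(t)-\Gamma(\tau))}|y(\tau)|.
\]
Next we recover $f_n=\hat w_d(\xi^n)$. By \eqref{OS}, the quantity $|\dot f_n+\sD_nf_n|$ is $\lesssim\mu(|y_{n-1}|+|y_{n+1}|)$ if $|\xi^n|\ge\frac12$. In the remaining case $n=0$ and $||\xi^{\pm1}|^2-1|\le3|\xi^0|$, so it is $\lesssim\mu(|f_{-1}|+|f_1|)$. Integrating, we get $|f(t)|\lessapprox|f(\tau)|+\sup_{[\tau,t]}|y|$. If $\xi_h=0$, then $|f|$ is non-increasing, by \eqref{struct}.

On the chain, the energy identity gives $\frac d{dt}|\hat w|\le\mu|f|$. Since $|y_n|\lesssim\la\xi^n\ra^2|f_n|$, we obtain the bound $M^Ce^{\Lambda'(\Gamma(t)-\Gamma(\tau))}$ from $H^2$ to $L^2$. For a general $w$, the part $(1-\PP)w$ solves the fractional heat equation and acts as a source in the equation for $\PP w$. So the same bound holds from $H^3$ to $L^2$.

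Finally, suppose $t-\tau\le2M^{-4}$. Then $M(t-\tau)^{1-\frac1{2\beta}}$ is small. Duhamel's formula shows that $\cU_\rho(t,\tau)$ maps $H^\ell$ to $H^{\ell+\varsigma}$ with norm $\lesssim(t-\tau)^{-\varsigma/2\beta}$. This holds first for $0\le\varsigma<2\beta$, and then for all $\varsigma\ge0$ by composition. This proves (a) on short intervals. On longer ones, use it on subintervals of length $M^{-4}$ at both ends, and the previous bound in between.

\medskip
\textbf{Proof of (b).} If $n\ne0$, then $|\xi^n|^{2\beta}\ge1+c$ by compactness of $\mathcal K$, and the claim follows. For $n=0$, the definition of $\mathcal O$ gives $|\xi_h|^2>2|\alpha|-\alpha^2\ge3\alpha^2$. From $\xi^0\cdot z=0$ we then get, for small $\epsilon_1$,
\[
|z_1|^2\le\frac2{1-\epsilon_1^2}\Big(\epsilon_1^2|z|^2+\frac13|z_d|^2\Big)\le3\epsilon_1^2|z|^2+|z_d|^2.
\]
It suffices to choose $\epsilon_1$ so that also $6\epsilon_1^2\le\min_{\mathcal K}|\xi^0|^{2\beta}$.

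\medskip
\textbf{Proof of (c).} By continuity of $\lambda$, there is $\xi_*\in\mathcal O$ with $\xi'=0$, $0<|\alpha|<\frac12$ and $\lambda>\max\{\Lambda_0,\Lambda-\frac\delta3\}$. A neighbourhood of $\xi_*$ lies in $\mathcal K$. Choose $t_*\ge1$ with $\Lambda e^{-t_*}<\frac\delta3$. Constants may now depend on $\delta$.

Put $\Psi(x)\triangleq\sum_n\sJ_n|q_n|^{1/2}\phi_{+,n}e^{i(\alpha+n)x}$. The equation $\sB\phi_+=\lambda\phi_+$ becomes
\[
(|\xi_h|^2-\partial_x^2)\big((\lambda+i\xi_1\cos x)\Psi\big)=i\xi_1\cos x\,\Psi.
\]
This is a regular second-order equation, invariant under $x\mapsto-x$. If $\Psi'(0)=0$, then $\Psi$ is even. Together with $\Psi(x+2\pi)=e^{2\pi i\alpha}\Psi(x)$, this forces $2\alpha\in\mathbb Z$. Hence $|\Psi'(0)|\gtrsim1$ near $\xi_*$.

Let $|\xi^0-\xi_*|\le e^{-\sqrt M}$. Let $z$ solve \eqref{ode} on $[0,t_*-t_0]$ with $\nu(\tau)=\mu(t_*-\tau)\gtrsim M$ and $z(0)=\phi_+$. Put $\mathcal E(\tau)\triangleq\exp(\lambda\int_0^\tau\nu)$. By \eqref{inside} and \eqref{sharp}, $|z|_\sharp\lesssim\mathcal E$. By \eqref{comp}, we have $[z,z]\le0$ and $|h_-(z)|\lesssim\mathcal E/M$. So \eqref{perp} gives $|z^\perp|\lesssim M^{-1/2}\mathcal E$. Inserting these bounds in the equation for $h_+$, we obtain
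\begin{equation}\label{zasy}
z(\tau)/\mathcal E(\tau)=e^{-\tau h_+(\sD\phi_+)}\phi_++O(M^{-1/2})\qquad\text{in }\ell^2.
\end{equation}
By interpolation with $|z|_\sharp\lesssim\mathcal E$, the error is also $o(1)$ in every polynomially weighted norm.

Now let $y$ correspond to $w=\cU_1(t,t_0)Q_S$. A direct computation gives
\[
y_n(t_0)=-i|q_n|^{1/2}(\alpha+n)\Theta,\qquad\Theta\triangleq\sum_{j<d}(S_{dd}-S_{jj})\xi_j^2.
\]
By \eqref{cone} and $|\xi'|^2\le e^{-2\sqrt M}$, we have $\Theta\gtrsim e^{-\sqrt M}X$. Since $\sB^\top\sJ=\sJ\sB$, the bilinear pairing $\sum_n\sJ_nz_n(t_*-t)y_n(t)$ does not depend on $t$. Moreover $\sum_n\sJ_n\phi_{+,n}y_n(t_0)=-\Psi'(0)\Theta$. So \eqref{zasy} gives
\[
\Big|\sum_n\sJ_n\phi_{+,n}y_n(t_*)\Big|\gtrsim\mathcal E(t_*-t_0)\,\Theta\gtrsim e^{(\Lambda-2\delta/3)M-\sqrt M}X.
\]
The left side is $\lesssim(\sum_n\la\xi^n\ra^{-2m}|\hat w(t_*,\xi^n)|^2)^{1/2}$. Since $R\ge L$, the lattice points $\xi^0$ under consideration have total mass $\gtrsim e^{-d\sqrt M}$. Squaring and summing over them proves (c). \qed

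\section{Commutator and heat estimates}
\begin{lemm}\label{comm}
Let $1<\beta<1+\frac d2$ and $|\ell|\le m$. Uniformly in $R$,
\[
\|[\PP\dv,\psi]f\|_{H^\ell}+\|[A,\psi]f\|_{H^{\ell-2\beta+1}}\lesssim\|\la\eta\ra^{2m}\widehat{\nabla\psi}\|_{L^1}\|f\|_{H^\ell}.
\]
\end{lemm}

\begin{proof}
The symbol of $\PP\dv$ is homogeneous of degree one and smooth away from $0$, so it is Lipschitz. Also $||\xi|^{2\beta}-|\xi-\eta|^{2\beta}|\lesssim|\eta|\la\eta\ra^{2\beta-1}\la\xi\ra^{2\beta-1}$, and $2\beta-1<m$. Now use $\la\xi\ra^\ell\le\la\eta\ra^{m}\la\xi-\eta\ra^\ell$ and Young's inequality.
\end{proof}

\begin{lemm}\label{heat}
For $j\ge0$ and $1\le p\le\infty$ we have $\|e^{-tA}\Delta_jf\|_{L^p}\lesssim\exp(-ct2^{2\beta j})\|\Delta_jf\|_{L^p}$. For $0<t\le1$, the kernel of $e^{-tA}\PP\dv$ is $O((r+|x|)^{-d-1})$ on $[-\pi,\pi]^d$. For $p\ge2$, $s<0$ and $0<t\le1$,
\begin{gather*}
\|e^{-tA}\PP\dv F\|_{L^p}\lesssim\min\big\{r^{-1}\|F\|_{L^p},\ r^{-1-d/p}\|F\|_{L^{p/2}}\big\},\\
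\|e^{-tA}f\|_{L^p}\lesssim r^s\|f\|_{B^s_{p,\infty}},\qquad\|e^{-tA}f\|_{L^2(0,1;L^p)}\lesssim\|f\|_{B^{-\beta}_{p,2}}.
\end{gather*}
\end{lemm}

\begin{proof}
On $\mathbb R^d$, integration by parts bounds the kernel of $e^{-tA}$, localized to $|\xi|\sim2^j$, by $C2^{jd}\la2^jx\ra^{-d-2}\exp(-ct2^{2\beta j})$. The operator $\PP\dv$ adds a factor $2^j$. Periodization and summation over $j$ give the first two assertions. The others follow from Young's inequality and Schur's test.
\end{proof}

We have also used the standard local theory which these estimates give by Kato's method \cite{Kato}. If $p\ge2$ and $d/p<2\beta-1$, then \eqref{NS} is locally well-posed in $L^p$. The solutions are smooth for positive times, where they depend continuously on the data in every $C^k$ norm, and they propagate Sobolev regularity. At a blow-up time $T_*$ the $L^p$ norm is at least $c(T_*-t)^{-(2\beta-1-d/p)/2\beta}$. Together with the uniqueness given by \eqref{bil}, this shows that the $L^\varrho L^p$ solutions of Lemma \ref{kick} are smooth.

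\end{document}
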